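\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\wZ}{\widetilde{Z}}
\newcommand{\wmu}{\widetilde{\mu}}
\newcommand{\Leb}{\mathrm{Leb}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title[Hypersurfaces of Convex Projective Manifolds]
{Totally Geodesic Hypersurfaces and the SRB Measure of Convex Projective Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In a closed strictly convex real projective manifold of dimension at least three, every complete totally geodesic hypersurface is either closed or dense. In the second case, almost every geodesic ray of the hypersurface equidistributes to the Sinai-Ruelle-Bowen measure of the ambient manifold. There are only finitely many closed ones, unless the manifold is hyperbolic and arithmetic.
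\end{abstract}
\maketitle

\section{Introduction}
A real projective structure on a manifold $M$ is a $(G,X)$-structure with $X=\mathbb{RP}^n$ and $G=\mathrm{PGL}(n+1,\R)$. It is strictly convex if $M=\Omega/\Gamma$, where $\Omega$ is a bounded convex domain of an affine chart with no segment in its boundary, and $\Gamma$ is a discrete subgroup of $G$ acting freely on $\Omega$. Hyperbolic structures are the case of an ellipsoid. Closed examples with other domains exist in every dimension $n\ge 2$ \cite{JM,Be1}. For $n\geq 4$, some of them live on manifolds with no hyperbolic structure \cite{Be2,Kap}.

These geometries keep a feature of hyperbolic geometry which is lost in variable Riemannian curvature: every tangent hyperplane is tangent to a totally geodesic hypersurface. Indeed, the geodesics of the Hilbert metric are the straight lines. So each projective hyperplane $P$ meeting $\Omega$ gives a complete totally geodesic immersion of $\Omega_P=\Omega\cap P$ into $M$. We call $P$ \emph{periodic}, and the immersed hypersurface \emph{closed}, if the stabilizer $\Gamma_P$ acts cocompactly on $\Omega_P$.

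For a closed hyperbolic manifold of dimension $n\ge3$, two theorems govern these hypersurfaces. Ratner \cite{Ra} and Shah \cite{Sh} proved that each of them is closed or dense. Margulis-Mohammadi \cite{MM} for $n=3$, and Bader-Fisher-Miller-Stover \cite{BFMS} in general, proved that infinitely many can be closed only if $M$ is arithmetic. Filip-Fisher-Lowe \cite{FFL} extended the second theorem to real analytic Riemannian metrics of negative curvature.

Neither homogeneous dynamics nor analyticity of the metric is available when $\Omega$ is not an ellipsoid. The automorphism group of $\Omega$ is then discrete, and $\partial\Omega$ is not even $C^2$. The closest result that we know is due to Dey-Douba-Tsouvalas \cite{DDT}. They show that $\Gamma$ has at least one dense orbit outside $\overline\Omega$, provided that it intersects the stabilizer of some ellipsoid Zariski-densely. By duality this produces one dense hypersurface.

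In this paper we prove both theorems for all closed strictly convex projective manifolds. The role of the Haar measure is played by the Sinai-Ruelle-Bowen measure $\mu_{SRB}$ of the geodesic flow $\phi^t$ on $HM=(TM\setminus\{0\})/\R_+^*$. Foulon and Kim \cite{FK1} showed that its entropy $h_{SRB}$ depends continuously on the structure. They also pointed out that this measure describes the boundary at Lebesgue almost every point, and that it is irreversible unless the structure is hyperbolic. Our first theorem shows that it also describes almost every point of \emph{every} non-periodic hyperplane section of the boundary.

\begin{theorem}\label{dense}
Let $M=\Omega/\Gamma$ be a closed strictly convex projective manifold of dimension $n\ge3$, and let $P$ be a hyperplane meeting $\Omega$. If $P$ is not periodic, then for Lebesgue almost every $\zeta\in\partial\Omega_P$, every $v\in H\Omega$ pointing to $\zeta$ satisfies
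$$\lim_{T\to\infty}\frac1T\int_0^T\psi(\phi^tv)\,dt=\int\psi\,d\mu_{SRB}\qquad\text{for all }\psi\in C(HM).$$
In particular a complete totally geodesic hypersurface of $M$ is closed or dense, and in the second case its tangent directions are dense in $HM$.
\end{theorem}

The irreversibility is the source of our second theorem.

\begin{theorem}\label{finite}
If a closed strictly convex projective manifold of dimension $n\ge 3$ contains infinitely many closed immersed totally geodesic hypersurfaces, then its projective structure is hyperbolic and $\Gamma$ is an arithmetic lattice.
\end{theorem}

Say that a complete flag of $\mathbb{RP}^n$ is \emph{tangent} to $\Omega$ if its point lies on $\partial\Omega$ and its hyperplane is tangent to $\partial\Omega$ there. The groups considered in \cite{DDT} are shown there to act minimally on tangent flags.

\begin{corollary}\label{orbits}
Let $M$ be as in Theorem \ref{dense}, and assume that $\Gamma$ acts minimally on the flags tangent to $\Omega$. Then every $\Gamma$-orbit in $\mathbb{RP}^n\setminus\overline\Omega$ is closed or dense in this set. If $\Omega$ is not an ellipsoid, all but finitely many of these orbits are dense.
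\end{corollary}

Theorem \ref{dense} also has a consequence for the shape of the boundary. In an affine chart containing $\overline\Omega$, let $\mathrm{Cap}(\zeta,\eps)$ be the set of points of $\Omega$ within distance $\eps$ of the tangent hyperplane at $\zeta$.

\begin{corollary}\label{shape}
Let $M$ be as in Theorem \ref{dense} and let $P$ be non-periodic. For Lebesgue almost every $\zeta\in\partial\Omega_P$,
$$\lim_{\eps\to0}\frac{\log\mathrm{vol}\,\mathrm{Cap}(\zeta,\eps)}{\log\eps}=1+\frac{h_{SRB}}2 .$$
\end{corollary}

\subsection*{Remarks}
\begin{itemize}
\item By Theorem \ref{finite}, a non-trivial projective deformation of a closed arithmetic hyperbolic manifold of dimension $n\geq 3$, however small, keeps only finitely many closed totally geodesic hypersurfaces.
\item Both theorems fail for $n=2$. We do not treat submanifolds of higher codimension, and we do not know whether the minimality assumption in Corollary \ref{orbits} always holds.
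\item Both theorems come from a classification of measures, Theorem \ref{class}. Its proof adapts the exponential drift of Benoist-Quint \cite{BQ} and Eskin-Mirzakhani \cite{EM}, which was carried to smooth dynamics in \cite{BRH,Katz,BEFR}. We use none of their theorems: here the drift is a computation with linear forms, and a maximal inequality controls the stopping times. The entropy argument is in the tradition of Ledrappier-Young \cite{LY} and Margulis-Tomanov \cite{MT}. Section \ref{averages} borrows a law of large numbers from Chaika-Eskin \cite{CE}, and gives a substitute for the avoidance estimates of Dani-Margulis \cite{DM} and Mozes-Shah \cite{MS}.
\end{itemize}

\section{Preliminaries}
Throughout, $M=\Omega/\Gamma$ is as in Theorem \ref{dense}. The letters $C,c,\kappa$ denote positive constants which may change from line to line. We write $A\asymp B$ if $cB\le A\le CB$.

\subsection{Projective structure}
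Let $V=\R^{n+1}$, and lift $\Gamma$ to a subgroup of $\mathrm{SL}^{\pm}(V)$ preserving a convex cone over $\Omega$. A point of $\overline\Omega$ and a vector of the closed cone above it are denoted by the same letter. We use the following results of Benoist \cite{Be0,Be1}.
\begin{itemize}
\item The boundary is $C^1$. It is also $\beta$-convex for some $\beta<\infty$: in a chart, $\mathrm{dist}(\zeta,T_\xi\partial\Omega)\ge c|\zeta-\xi|^\beta$ for $\xi,\zeta\in\partial\Omega$. The dual domain $\Omega^*$ is strictly convex and $\Gamma$ acts cocompactly on it.
\item The Hilbert metric $d$ is Gromov hyperbolic, and $\phi^t$ is a transitive $C^{1+\alpha}$ Anosov flow. A weak stable (unstable) leaf consists of the geodesics with a given forward (backward) endpoint.
\item If $\Omega$ is not an ellipsoid, the Zariski closure of $\Gamma$ contains $\mathrm{SL}(V)$.
\end{itemize}

For $\xi\in\partial\Omega$ let $\theta_\xi\in V^*$ be a form, positive on the cone, whose kernel is the tangent hyperplane at $\xi$. Given $\eta\in\partial\Omega\setminus\{\xi\}$, put $E=\ker\theta_\xi\cap\ker\theta_\eta$ and scale so that $\theta_\xi(\eta)=1$. In the chart $\{\theta_\xi=1\}$ the boundary is the graph of a $C^1$ convex function $F$:
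\begin{equation}\label{graph}
\partial\Omega\setminus\{\xi\}=\{\eta+e+F(e)\xi:\ e\in E\}.
\end{equation}
The coordinate $e$ makes $\partial\Omega\setminus\{\xi\}$ an affine space $\A_\xi$ of dimension $n-1$. Its affine functions are the quotients $f/\theta_\xi$ with $f\in V^*$ and $f(\xi)=0$. So this structure does not depend on $\eta$, and it is $\Gamma$-equivariant. Its Lebesgue measure class is that of $\partial\Omega$.

Fix a smooth $\Gamma$-equivariant family of Euclidean norms $|\cdot|_x$ on $V$, $x\in\Omega$, all inducing the same volume. The dual norms are denoted in the same way. By cocompactness,
\begin{equation}\label{lip}
|\cdot|_y\le e^{Cd(x,y)}|\cdot|_x ,
\end{equation}
and the splitting $V=\R\xi\oplus E\oplus\R\eta$ is uniformly transverse for $|\cdot|_x$ when $x$ lies on the geodesic $(\xi,\eta)$.

Let $\xi,x,y,\eta$ be aligned in this order, with $d(x,y)=t$. The holonomy is a projective Anosov representation (\cite{Be1}, \cite[Proposition 6.1]{GW}). This means that for $0\ne e\in E$,
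\begin{equation}\label{dom}
\frac{|\eta|_y}{|\eta|_x}\le Ce^{-ct}\frac{|e|_y}{|e|_x},\qquad
\frac{|e|_y}{|e|_x}\le Ce^{-ct}\frac{|\xi|_y}{|\xi|_x}.
\end{equation}
For any two points of $\Omega$ put
$$N(x,y)=\max_{0\ne g\in V^*}\frac{|g|_y}{|g|_x},\qquad S(x,y)=\frac{N(y,x)}{N(x,y)^n}.$$
Both change by a bounded factor when $x$ and $y$ move a bounded distance. For aligned points as above, \eqref{dom} gives
\begin{gather}
N(x,y)\asymp\frac{|\theta_\xi|_y}{|\theta_\xi|_x}\asymp\frac{|\eta|_x}{|\eta|_y},\qquad N(y,x)\asymp\frac{|\xi|_y}{|\xi|_x},\label{N}\\
|g|_y\le Ce^{-ct}N(x,y)\,|g|_x\quad\text{for all } g\in V^* \text{ with } g(\eta)=0.\label{slow}
\end{gather}
We record three consequences.

First, write $x=\eta+\xi$ and $y=\eta+e^{-2t}\xi$. By compactness $|\eta|_x\asymp|\xi|_x$ and $|\eta|_y\asymp e^{-2t}|\xi|_y$. Hence $N(x,y)N(y,x)\asymp e^{2t}$.

Second, the norms have the same volume. So $E$ carries the volumes $\mathrm{vol}_y\asymp\frac{|\xi|_x|\eta|_x}{|\xi|_y|\eta|_y}\mathrm{vol}_x$, and
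\begin{equation}\label{vol}
\mathrm{vol}\{e\in E:|e|_y<|\eta|_y\}\asymp S(x,y)\,\mathrm{vol}\{e\in E:|e|_x<|\eta|_x\}.
\end{equation}

Third, if $d(p,y)\le R$, then by compactness the $\eta$-component of $p$ has $|\cdot|_y$-norm at least $c_R|p|_y$. By \eqref{dom}, the angle measured with $|\cdot|_x$ satisfies
\begin{equation}\label{angle}
\angle_x(p,\eta)\le C_Re^{-ct}.
\end{equation}

\subsection{Lyapunov exponents and the SRB measure}
The measure $\mu_{SRB}$ is the unique invariant probability measure with absolutely continuous conditional measures on weak unstable leaves. It is ergodic, it has full support, and its entropy is the sum of its positive Lyapunov exponents \cite{BR,LY}; see also \cite{FK1}. Crampon \cite{Cr} proved that the topological entropy of $\phi^t$, and hence $h_{SRB}$, is less than $n-1$ unless $\Omega$ is an ellipsoid.

Let $\chi_1\ge\dots\ge\chi_{n+1}$ be the Lyapunov exponents, for $\mu_{SRB}$, of the norms $|\cdot|_x$ on $V^*$ along geodesics. Their sum is zero. We will use irreversibility in the following form.

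\begin{lemma}\label{chi2}
We have $h_{SRB}=n\chi_1+\chi_{n+1}$. If $\Omega$ is not an ellipsoid, then $\chi_2>0$.
\end{lemma}
\begin{proof}
The forward endpoint identifies a strong unstable leaf with $\A_\xi$. It therefore identifies the unstable space at $y$ with $E$, normed up to a bounded factor by $|e|_y/|\eta|_y$. By \eqref{vol} the unstable Jacobian is comparable to $1/S(x,y)$, which gives the formula. Since $\chi_1-\chi_{n+1}=2$, it can be written
$$h_{SRB}=n-1-\tfrac{n+1}2(\chi_2+\dots+\chi_n).$$
Now apply Crampon's inequality.
\end{proof}

\subsection{The geodesic flow along hyperplanes}
Let $\HH$ be the space of co-oriented hyperplanes meeting $\Omega$, and let $-P$ be $P$ with the opposite co-orientation. A hyperplane is periodic if and only if its orbit is locally finite in $\HH$. There are countably many periodic hyperplanes, since $\partial\Omega_P$ is then the limit set of a finitely generated subgroup of $\Gamma$.

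Let $W$ be the space of pairs $(\xi,u)$, where $u=f/\theta_\xi$ is a non-constant affine function on $\A_\xi$. It is topologized as the space of pairs $(\theta_\xi,f)$ modulo a common positive factor. Put
$$\wZ=\{(\xi,u,\eta):\ (\xi,u)\in W,\ \eta\in\A_\xi,\ u(\eta)=0\},\qquad Z=\wZ/\Gamma,$$
and define a flow by
$$a_t(\xi,u,\eta)=(\xi,e^tu,\eta).$$
A point $z\in\wZ$ determines the hyperplane $P(z)=\ker f\in\HH$, co-oriented by $f$, and the geodesic $(\xi(z),\eta(z))$ inside it. Let $\wZ_P=\{z:P(z)=P\}$.

Let $(x_s)$ be this geodesic with unit speed. By \eqref{N} and \eqref{slow}, for a fixed large $T_0$ the function
$$s\longmapsto\frac1{T_0}\int_s^{s+T_0}\log\frac{|\theta_\xi|_{x_\tau}}{|f|_{x_\tau}}\,d\tau$$
has derivative between two positive constants. Let $x(z)$ be the point $x_s$ at which it vanishes. Then
\begin{equation}\label{base}
|f|_{x(z)}\asymp|\theta_\xi|_{x(z)},
\end{equation}
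and this property determines $x(z)$ on the geodesic up to a bounded distance.

Let $\pi(z)\in H\Omega$ be the direction at $x(z)$ pointing to $\eta$. The map $z\mapsto(\pi(z),P(z))$ identifies $\wZ$ equivariantly with a sphere bundle over $H\Omega$. So $Z$ is compact, and $a_t$ is the lift of the geodesic flow run at a continuous speed $r(z)>0$. We give $\wZ$ an invariant Riemannian distance $d$ from this identification.

We fix a bounded Borel fundamental domain $D_0\subset\Omega$ and a point $o\in D_0$. We put $D=\{z:x(z)\in D_0\}$, and we let $D'$ be a sufficiently large compact neighborhood of $D$.

Through $z=(\xi,u,\eta)$ pass two affine spaces, parametrized by $\zeta\in\A_\xi$:
$$\LL(z)=\{(\xi,u,\zeta):u(\zeta)=0\}\ \subset\ \UU(z)=\{(\xi,u-u(\zeta),\zeta):\zeta\in\A_\xi\}.$$
The word \emph{leaf} will mean a set $\LL(z)$. The leaves are the fibres of $\wZ\to W$, and they have dimension $n-2\ge1$. The leaf $\LL(z)$ is a copy of $\partial\Omega_{P(z)}\setminus\{\xi\}$. The flow is the identity in the coordinate $\zeta$.

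Give the translation space $E$ of $\UU(z)$ the norm $\|e\|_z=|e|_{x(z)}/|\eta|_{x(z)}$. By compactness, for $w\in\UU(z)$ the quantity $\|w-z\|_z$ is bounded (small) if and only if $d(w,z)$ is bounded (small). In that case $\|\cdot\|_w\asymp\|\cdot\|_z$. Let $B(z)$ be the open unit ball about $z$ in $\LL(z)$, and put
$$B_t(z)=a_{-t}B(a_tz),\qquad J(z,t)=\log\frac{|B(z)|}{|B_t(z)|}.$$
Here $|\cdot|$ is any Lebesgue measure on the leaf. The set $B_t(z)$ is an ellipsoid centred at $z$, and $RB_t(z)$ denotes its dilate by $R$. The function $J$ is a continuous additive cocycle.

\begin{lemma}\label{balls}\hfill
\begin{enumerate}
\item $B_t(z)\subset Ce^{-ct}B(z)$ for $t\ge0$.
\item If $t'\ge t$ and $B_{t'}(z')$ meets $B_t(z)$, then $B_{t'}(z')\subset CB_t(z)$.
\item $e^{-J(z,t)}\asymp e^tS(x(z),x(a_tz))$ for $t\ge0$.
\item If $z,z'\in\wZ_P$, $\eta(z)=\eta(z')$ and $d(z,z')\le R$, then $d(a_tz,a_tz')\le C_R$ for all $t\ge0$.
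\end{enumerate}
\end{lemma}
\begin{proof}
Assertion (1) is the first inequality of \eqref{dom}. For (2), apply $a_t$ to reduce to $t=0$. By (1), the points $z$ and $z'$ are then at bounded distance, so their norms are comparable.

For (3), the volumes of the unit balls of $\|\cdot\|_{a_tz}$ and $\|\cdot\|_z$ in $E$ are compared by \eqref{vol}. By \eqref{base}, the linear part of $e^tu$ has norm $\asymp1$ for $\|\cdot\|_{a_tz}$. So the first ball has width $\asymp e^{-t}$ as measured by $u$, and the second has width $\asymp 1$. The volume of an ellipsoid is proportional to this width times the volume of its central section by $\ker du$.

For (4), write $u=f/\theta$ and $u'=f/\theta'$ with the same $f$. Let $y=x(a_tz)$, and let $y'$ be a point of the ray of $z'$ at bounded distance from $y$. By \eqref{N} and \eqref{base}, $|\theta'|_{y'}\asymp|\theta|_y\asymp e^t|f|_{y'}$. Hence $y'$ is at bounded distance from $x(a_tz')$.
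\end{proof}

For $Q=\ker g\in\HH$ and $x=x(z)$ put
$$\delta(z,Q)=\frac{\big|g|_{P(z)}\big|_x}{|g|_x},\qquad b(z,Q)=\frac{|g(\eta)|}{|g|_x|\eta|_x}\le\delta(z,Q).$$
These measure the distance to $Q$ from $P(z)$ and from $\eta(z)$, as seen from $x$. Fix $\eps_0>0$ such that $Q$ passes within distance $1$ of $x(z)$ whenever $\delta(z,Q)\le\eps_0$. The next lemma is where $n\ge3$ is used.

\begin{lemma}\label{good}
If $Q\ne\pm P(z)$ and $\eps>0$, then
$$\big|\{w\in RB(z):\ b(w,Q)\le\eps\,\delta(w,Q)\}\big|\le C_R\,\eps^\kappa\,|B(z)|.$$
\end{lemma}
\begin{proof}
We may assume that $z\in D$, that $\eps$ is small, and that $\xi$, $\eta$ and $g|_{P(z)}$ have norm one at $x(z)$. Use the coordinate $e\in E\cap P(z)$ of \eqref{graph}. The set in question lies in $\{|\ell+aF|\le C\eps\}$, where $a=g(\xi)$ and $\ell(e)=g(\eta+e)$. On $RB(z)$ the function $F$ is uniformly bounded, and $\beta$-convexity gives
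$$F(e+h)+F(e-h)-2F(e)\ge c|h|^\beta .$$
Suppose $|a|\ge\sqrt\eps$. The function $\ell/a+F$ is convex and satisfies the same inequality. So the set meets each line in at most two intervals, of length at most $C\eps^{1/(2\beta)}$. If $|a|<\sqrt\eps$, the affine function $\ell$ has norm at least $c$, and the set lies in $\{|\ell|\le C\sqrt\eps\}$.
\end{proof}

\subsection{Horospherical measures}
Let $\mu$ be an $a_t$-invariant probability measure on $Z$, with lift $\wmu$ to $\wZ$. We call $\mu$ \emph{horospherical} if the conditional measures of $\wmu$ on the leaves are Lebesgue measures. We call it \emph{full} if the same holds on the spaces $\UU(z)$. If $\mu$ is full, then $\pi_*(r\mu)$ is $\phi^t$-invariant and absolutely continuous along weak unstable leaves. Hence it is a multiple of $\mu_{SRB}$.

A \emph{test function} is a compactly supported function on $\wZ$ whose derivatives of all orders along the leaves are continuous on $\wZ$. Consider test functions $\varphi$ supported in local trivializations of $\wZ\to W$, and coordinate derivatives $\partial$ along the fibres. The measure $\mu$ is horospherical if and only if
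\begin{equation}\label{test}
\int\partial\varphi\,d\wmu=0
\end{equation}
for all of them, and countably many of these conditions suffice. So weak limits of horospherical measures are horospherical.

Almost every ergodic component of a horospherical measure is horospherical. Indeed, the ergodic component of $z$, defined by backward time averages, is constant on leaves by Lemma \ref{balls}(1). So \eqref{test} still holds when $\wmu$ is multiplied by any bounded function of that component.

\begin{lemma}\label{max}
Let $\mu$ be horospherical, let $A\subset Z$ be a Borel set, identified with its lift, and let $\eps>0$. Then
$$\mu\{z:\ |A\cap B_t(z)|>\eps|B_t(z)|\text{ for some }t\in\R\}\le C\mu(A)/\eps .$$
\end{lemma}
\begin{proof}
It suffices to treat the range $t\ge-T$ with a constant independent of $T$. Applying $a_{-T}$, which preserves $\mu$, we may take $T=0$. Then $B_t(z)\subset D'$ for $z\in D$. By Lemma \ref{balls}(2), the Vitali covering argument applies on each leaf. It bounds the Lebesgue measure of the bad points in $D$ by $C|A\cap D'|/\eps$. Integrate over the leaves and use $\wmu(A\cap D')\le C\mu(A)$.
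\end{proof}

\subsection{The Liouville measure of a hyperplane}
Each $\Omega_P$ carries a natural measure on its oriented geodesics, namely the Liouville measure of its Funk metric; compare \cite{Fa}. For closed surfaces it is the Liouville current of \cite{BCLS}. For divisible domains it is the SRB current, whose product structure is described in \cite{FK2}. We need it for all hyperplanes, so we construct it.

\begin{lemma}\label{liou}
There are $a_t$-invariant Radon measures $\lambda_P$ on $\wZ_P$, with $\gamma_*\lambda_P=\lambda_{\gamma P}$ for $\gamma\in\Gamma$, such that:
\begin{enumerate}
\item $\lambda_P=\int\Leb_\xi\otimes dt\ d\sigma_P(\xi)$, where $\sigma_P$ is a finite measure without atoms on $\partial\Omega_P$, and $\Leb_\xi$ is a Lebesgue measure on $P\cap\A_\xi$ depending continuously on $\xi$;
\item a ball of radius $R>0$ centred on $\wZ_P$ has mass between $c_R$ and $C_R$, uniformly in $P$;
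\item if $P$ is periodic and $\omega$ is a $\Gamma_P$-invariant continuous $1$-form on $\Omega_P$, then $\int_{\wZ_P/\Gamma_P}\omega(\dot x)\,d\lambda_P=0$, where $\dot x=\frac d{dt}x(a_tz)|_{t=0}$.
\end{enumerate}
\end{lemma}
\begin{proof}
View $P$ as an $n$-dimensional vector space, and choose dual volume elements on $P$ and $P^*$. The dual domain of $\Omega_P$ is strictly convex with $C^1$ boundary. Parametrize that boundary locally by forms $\theta_s\in P^*$, $s\in\R^{n-2}$. Define $\Xi_s\in P$ by
$$g(\Xi_s)=\pm\det(g,\theta_s,\partial_1\theta_s,\dots,\partial_{n-2}\theta_s),\qquad g\in P^*.$$
This vector lies above the point $\xi_s$ where $\ker\theta_s$ touches $\partial\Omega_P$. We choose the sign so that it lies in the closed cone. On the chart $\{\theta_s=1\}$ consider the induced Lebesgue measure $dx$ and the constant vector field $-\Xi_s$. Its orbits are the geodesics issuing from $\xi_s$. In the coordinates $(x,s)$ on $\wZ_P$, define $\lambda_P$ by
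\begin{equation}\label{flux}
\dot x\ d\lambda_P=-\Xi_s\,dx\,ds .
\end{equation}

If $\theta_s$ is multiplied by $k$, then $\Xi_s$ is multiplied by $k^{n-1}$. The change of chart multiplies the projective vector field by a further factor $k$, and $dx$ by $k^{-n}$. So \eqref{flux} does not depend on the scaling of $\theta_s$. It clearly does not depend on the parameter or on the volume element. This proves equivariance. A constant field preserves $dx$, and its flux is a Lebesgue measure on the space of its orbits. This proves invariance under the flow and (1).

Now fix a vector $x$ and normalize $\theta_s(x)=1$. Then $\theta_s$ runs over the boundary of a convex body $K_x$, the section of the dual cone by $\{\theta(x)=1\}$. The class of $-\Xi_s\,ds$ modulo $x$ is the vector area element of $\partial K_x$. Its integral vanishes by the divergence theorem, which proves (3). We also see that, on the directions at $x$, the measure $\lambda_P$ is the surface area measure of $K_x$ times a positive continuous function. This area measure has full support since $\partial K_x$ is $C^1$, and it depends weakly continuously on the body. So $\lambda_P$ has full support in $\wZ_P$ and depends continuously on $P$. Cocompactness gives (2).
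\end{proof}

If $P$ is periodic, the image $Z_P$ of $\wZ_P$ in $Z$ is compact. The measure $\sum_{Q\in\Gamma P}\lambda_Q$ then defines, after normalization, a horospherical measure $\mu_P$ on $Z_P$.

\section{Time averages along a leaf}\label{averages}
Call a bounded, compactly supported Borel function $\varphi$ on $\wZ$ \emph{balanced} if it is uniformly Lipschitz along the leaves and has integral zero on each leaf.

\begin{lemma}\label{lln}
Let $\varphi$ be balanced and $\psi=\sum_{\gamma\in\Gamma}\varphi\circ\gamma$. On every leaf, $\frac1T\int_0^T\psi(a_tw)\,dt\to0$ for Lebesgue almost every $w$.
\end{lemma}
\begin{proof}
Fix $B=B(z)$ and $t\ge s\ge0$. On $\LL(z)$, the function $\psi\circ a_t$ is the sum of the functions $\varphi\circ\gamma a_t$. They have integral zero, and their supports have bounded overlap. Each support lies in $CB_t(w)$ for any of its points $w$. By Lemma \ref{balls}(1), the function $\psi\circ a_s$ varies by at most $Ce^{-c(t-s)}$ on each support. Moreover, the supports which meet both $B$ and its complement lie within $Ce^{-ct}$ of $\partial B$. Hence
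$$\Big|\int_B\psi(a_tw)\psi(a_sw)\,dw\Big|\le Ce^{-c(t-s)}|B| .$$
The square of the time average therefore has mean $O(1/T)$ on $B$. This gives almost everywhere convergence along $T=k^2$, which suffices since $\psi$ is bounded.
\end{proof}

The functions $\partial\varphi$ of \eqref{test} are balanced. So for almost every $w$ on any leaf, every weak limit of the measures
\begin{equation}\label{emp}
\frac1T\int_0^T\mathrm{Dirac}_{a_tw}\,dt,\qquad T\to\infty,
\end{equation}
is horospherical.

\begin{proposition}\label{avoid}
Let $m$ be a $\Gamma$-invariant Radon measure on $\HH$. For $0<\rho<\eps_0$ put $\Phi_\rho(z)=m\{Q:0<\delta(z,Q)<\rho\}$. On every leaf, for Lebesgue almost every $w$,
$$\limsup_{T\to\infty}\frac1T\int_0^T\Phi_\rho(a_tw)\,dt\le C_m\rho^\kappa .$$
Consequently $\int\Phi_\rho\,d\mu\le C_m\rho^\kappa$ for every horospherical measure $\mu$.
\end{proposition}
\begin{proof}
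Fix $w$ and $Q\ne\pm P(w)$. Consider a component of
$$\{t\in[0,T]:\delta(a_tw,Q)<\eps_0\}$$
which does not contain $0$ and on which $\delta$ falls below $\rho$. Let $t_0$ and $t_0+L$ be its endpoints. By \eqref{lip} and \eqref{angle}, for $0\le s\le L$,
$$\delta(a_{t_0+s}w,Q)\ge\eps_0e^{-Cs},\qquad b(a_{t_0+s}w,Q)\le Ce^{-c(L-s)}.$$
Thus $L\ge c\log(\eps_0/\rho)$, and $b/\delta\le Ce^{-cL}$ on a fixed initial proportion of the component. So there is $\eps=C\rho^c$ such that the function
$$\Theta(z)=m\{Q:\ 0<\delta(z,Q)\le\eps_0,\ b(z,Q)\le\eps\,\delta(z,Q)\}$$
satisfies
$$\int_0^T\Phi_\rho(a_tw)\,dt\le C\int_0^T\Theta(a_tw)\,dt+\int_{0<\delta(w,Q)<\eps_0}\min(T,L_Q)\,dm(Q).$$
Here $L_Q$ is the first time at which $\delta(a_tw,Q)=\eps_0$. By \eqref{angle} it is finite unless $\eta(w)\in Q$. By Lemma \ref{good} and Fubini's theorem, for almost every $w$ it is finite for $m$-almost every $Q\neq\pm P(w)$. The last integral is then $o(T)$ by dominated convergence.

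It remains to bound the averages of $\Theta$. Let $\mathcal K\subset\HH$ be the compact set of hyperplanes passing within distance $1$ of $\overline{D_0}$. Let $h(s)=\max(0,\min(1,2-s))$ and
$$\Theta'(z)=\int_{\mathcal K\setminus\{\pm P(z)\}}h\Big(\frac{|g(\eta(z))|}{C_1\eps\,\big|g|_{P(z)}\big|_o\,|\eta(z)|_o}\Big)\,dm(\ker g),$$
with the constant $C_1$ chosen so that $\Theta\le\Theta'$ on $D$. The function $\Theta'$ is Lipschitz along the leaves, uniformly on compact sets. Take test functions $\varphi_1,\varphi_2$ with values in $[0,1]$, such that $\varphi_1=1$ on $D$ and $\varphi_2=1$ on $B(z)$ for all $z\in\mathrm{supp}\,\varphi_1$. By Lemma \ref{good}, there is a function $k$, constant on leaves, with $0\le k\le C\eps^\kappa m(\mathcal K)$, such that $\varphi=\varphi_1\Theta'-k\varphi_2$ is balanced. Then
$$\Theta\le\sum_\gamma\varphi\circ\gamma+C\eps^\kappa m(\mathcal K),$$
and Lemma \ref{lln} gives the first assertion. The second follows from Birkhoff's theorem.
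\end{proof}

\section{Classification of horospherical measures}
\begin{theorem}\label{class}
An ergodic horospherical measure is either full, or equal to $\mu_P$ for a periodic hyperplane $P$.
\end{theorem}

Throughout this section $\mu$ is ergodic, horospherical and not full. We first show that the forward endpoint determines the hyperplane up to finitely many choices. We then compare entropies in the two directions of time.

\subsection{Transverse measures}
Since $\wmu$ is flow invariant, it is the product of $dt$ with a $\Gamma$-invariant Radon measure on the space of orbits $(\xi,P,\eta)$. Disintegrate the latter over the map $(\xi,P,\eta)\mapsto(\xi,\R_+^*du)$, whose fibres are copies of $\A_\xi$. On a $\Gamma$-invariant set of fibres of full measure, the conditional measures are Radon, equivariant up to a scalar, and invariant under translation by $\ker du$.

For $z=(\xi,u,\eta)$ over such a fibre, write the conditional measure as
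$$\int_\R\Leb_{\{u=s\}}\,d\nu_z(s),$$
where the Lebesgue measures on the level sets are translates of each other. For almost every $z$ we can normalize $\nu_z$ by $\int\max(0,1-|s|)\,d\nu_z=1$. By construction, $\nu_z$ is $\Gamma$-invariant and constant on leaves. Replacing $u$ by $e^tu+s_0$ replaces $\nu_z$ by a multiple of its image under $s\mapsto e^ts+s_0$.

\begin{lemma}\label{notrans}
For almost every $z$, no non-trivial translate of $\nu_z$ is proportional to $\nu_z$.
\end{lemma}
\begin{proof}
The translations preserving $\nu_z$ up to a scalar form a closed subgroup of $\R$, which $a_t$ dilates by $e^t$. By Poincar\'e recurrence and ergodicity, it is almost always $\{0\}$ or almost always $\R$. In the second case $\nu_z$ is proportional to $e^{k(z)s}ds$, with $k(a_tz)=e^{-t}k(z)$. Recurrence gives $k=0$, so $\mu$ would be full.
\end{proof}

\subsection{The drift}
A \emph{drifting sequence} consists of points $q_j,q_j'\in\wZ$ with a common limit, and times $t_j\to\infty$, such that
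$$\delta(q_j,P_j')=e^{-t_j},\qquad\text{where }P_j'=P(q_j').$$

\begin{lemma}\label{limit}
Given a drifting sequence, there are for large $j$ functions $s_j:B(q_j)\to\R$ with $|s_j(w)|\asymp b(w,P'_j)/\delta(w,P_j')$ and the following property. If $w_j\in B(q_j)$ and $\gamma_j\in\Gamma$ satisfy
$$\gamma_ja_{t_j}w_j\to(\xi,u,\eta),\qquad s_j(w_j)\to s,$$
then the image of $\gamma_ja_{t_j}q'_j$ in $W$ converges to $(\xi,u+s)$.
\end{lemma}
\begin{proof}
We drop the index $j$ and put $x=x(q)$. Write the affine functions of $q$ and $q'$ as $f/\theta$ and $(f+g)/\theta'$, where $|\theta|_x=1$ and $g$ is orthogonal to $f$ for $|\cdot|_x$. Then $|\theta'-\theta|_x\to0$ and $|g|_x\asymp e^{-t}$. For $w\in B(q)$ with endpoint $\zeta=\eta(w)$, define
$$s(w)=e^tg(\zeta)/\theta(\zeta).$$
It has the stated size, since $\theta(\zeta)\asymp|\zeta|_x$.

Let $y=x(a_tw)$. The form $e^tg-s(w)\theta$ vanishes at $\zeta$ and has bounded norm at $x$. By \eqref{N} and \eqref{slow},
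$$|e^tg-s(w)\theta|_y=o(|\theta|_y),\qquad|\theta'-\theta|_y=o(|\theta|_y).$$
Apply $\gamma$ and divide all forms by $|\theta|_y$. The pair $(\theta,e^tf)$ then converges to a pair $(\theta_\infty,f_\infty)$ representing $(\xi,u)$. By the last display, the pair $(\theta',e^tf+e^tg)$ converges to $(\theta_\infty,f_\infty+s\theta_\infty)$.
\end{proof}

\begin{lemma}\label{match}
There is $\eps_1>0$, depending only on the geometry, with the following property. Let $(q_j,q_j',t_j)$ be a drifting sequence. Let $G_j\subset B(q_j)$ and $G'_j\subset B(q_j')$ have relative measure at least $1-\eps_1$. Then, along a subsequence, there are $w_j\in G_j$, $w_j'\in G'_j$ and $\gamma_j\in\Gamma$ with
$$\gamma_ja_{t_j}w_j\to(\xi,u,\eta),\qquad\gamma_ja_{t_j}w_j'\to(\xi,u+s,\eta'),\qquad s\ne0.$$
\end{lemma}
\begin{proof}
The functions $s_j$ are uniformly bounded, and for bounded $s$ the leaf over $(\xi,u+s)$ passes at bounded distance from $(\xi,u,\eta)$. So Lemma \ref{limit} and compactness give a constant $R$, depending only on the geometry, with the following property. For large $j$, every $w\in\frac12B(q_j)$ has a \emph{partner} $w'\in\LL(q_j')$ with $d(a_{t_j}w,a_{t_j}w')\le R$.

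By \eqref{angle}, the point $x(a_{t_j}w')$ is uniformly close to $\eta(w)$ in $\overline\Omega$. The geodesic of $w'$ passes through it and starts at $\xi(q'_j)$, which stays away from $\eta(w)$. By strict convexity, $\eta(w')$ is uniformly close to $\eta(w)$. Hence $w'\in\frac34B(q_j')$ for large $j$.

We drop the index $j$, and assume $\eps_1\le2^{-n}$. By Lemma \ref{good} there is a constant $s_0>0$ such that
$$G^\circ=\{w\in G\cap\tfrac12B(q):|s(w)|\ge s_0\}$$
has measure at least $2^{-n}|B(q)|$. Choose a maximal family of points $p_i\in G^\circ$ such that the $a_tp_i$ are $R'$-separated, and let $p_i'$ be their partners. Here $R'$ is a constant so large that the balls $B(a_tp_i')$ are disjoint.

The sets $CB_t(p_i)$ cover $G^\circ$, so $\sum_ie^{-J(p_i,t)}\ge c$. By Lemma \ref{balls}(3), $J(p_i',t)=J(p_i,t)+O(1)$. The sets $B_t(p_i')$ are disjoint, and for large $j$ they lie in $B(q')$. Thus they fill a proportion at least $c_1$ of $B(q')$, where $c_1>0$ does not depend on $\eps_1$.

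Take $\eps_1<c_1$. Then $G'$ meets one of these sets. We obtain $w\in G^\circ$ and $w'\in G'$ with $d(a_tw,a_tw')$ bounded. Pass to a subsequence and apply Lemma \ref{limit}.
\end{proof}

\begin{proposition}\label{finitely}
There are an integer $N_0$ and a set $G\subset\wZ$ of full $\wmu$-measure such that, for every $\eta\in\partial\Omega$, the set $\{P(z):z\in G,\ \eta(z)=\eta\}$ has at most $N_0$ elements.
\end{proposition}
\begin{proof}
By Lusin's theorem, there is a compact set $K\subset Z$ of measure close to $1$ on which $\nu_z$ is defined, depends weakly continuously on $z$, and satisfies the conclusion of Lemma \ref{notrans}. By Lemma \ref{max}, we can choose it so that
$$K'=\{z\in K:\ |K\cap B_t(z)|\ge(1-\eps_1)|B_t(z)|\text{ for all }t\in\R\}$$
has measure greater than $1/2$. We identify both sets with their lifts.

\smallskip
\emph{Claim. There is $\rho>0$ with the following property. Suppose that $\eta(p)=\eta(p')$ and $P(p')\ne\pm P(p)$. Then for all large $\tau$ with $a_\tau p\in K'$, no point of $K'$ on the orbit of $p'$ lies within $\rho$ of $a_\tau p$.}
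\smallskip

Suppose that the claim fails for $\rho=1/j$ and a pair $p_j,p_j'$, and put $P_j'=P(p_j')$. The two geodesics are asymptotic. Moving $p_j$ forward, we may assume that its ray stays within $1/j$ of the geodesic of $p_j'$ in $H\Omega$. Choose $\tau_j>0$ with $e^{\tau_j}\delta(p_j,P_j')>1$, such that $z_j=a_{\tau_j}p_j\in K'$ lies within $1/j$ of a point $z'_j=(\xi'_j,u'_j,\eta_j)\in K'$ on the orbit of $p_j'$.

We have $\delta(z_j,P'_j)\to0$. By the intermediate value theorem, there is $t_j\in(0,\tau_j)$ such that $q_j=a_{-t_j}z_j$ satisfies $\delta(q_j,P_j')=e^{-t_j}$. By \eqref{lip}, $t_j\to\infty$. After translating by $\Gamma$ and passing to a subsequence, $q_j$ converges to a point $q$.

Then $\xi_j'\to\xi(q)$, and $P'_j\to P(q)$ up to co-orientation. So there are real numbers $k_j\ne0$ such that
$$q_j'=(\xi_j',\,k_je^{-t_j}u_j',\,\eta_j)\longrightarrow q.$$
This is a drifting sequence. Since $\eta_j\in P_j'$, we have $s_j(q_j)=0$. As $q_j$ and $q_j'$ have the same forward endpoint, Lemma \ref{limit} gives $d(a_{t_j}q_j',z_j)\to0$. But $d(z_j',z_j)\to0$ as well, so $k_j\to1$. We may therefore take $k_j=1$, that is, $q_j'=a_{-t_j}z_j'$.

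Since $z_j,z_j'\in K'$, Lemma \ref{match} applies to the sets $B(q_j)\cap a_{-t_j}K$ and $B(q'_j)\cap a_{-t_j}K$. It gives two limit points $w=(\xi,u,\eta)$ and $w'=(\xi,u+s,\eta')$ in $K$, with $s\ne0$. Since $\nu$ is constant on leaves and continuous on $K$,
$$\nu_w=\lim\nu_{z_j}=\lim\nu_{z_j'}=\nu_{w'}.$$
But $\nu_{w'}$ is proportional to the translate of $\nu_w$ by $s$. This contradicts the choice of $K$ and proves the claim.

Let $G$ be the set of points whose forward orbit spends the asymptotic proportion $\mu(K')$ of its time in $K'$. Take $p_1,\dots,p_l\in G$ with the same forward endpoint, and with hyperplanes distinct up to sign. For large $T$, the orbit segments $\{a_\tau p_i:T\le\tau\le2T\}$ lie over the $1$-neighborhood of one geodesic segment of length at most $CT$. So they are covered by $C_\rho T$ sets of diameter less than $\rho$. Each orbit segment spends time at least $T/3$ in $K'$, and time at most $C$ in each of these sets. By the claim, each set contains points of $K'$ from at most one segment. Hence $l\le3CC_\rho$.
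\end{proof}

\subsection{Entropy}
We now prove Theorem \ref{class}. Choose $D_0$ so that its boundary is null for the projection of $\wmu$, and identify $(Z,\mu)$ with $(D,\wmu|_D)$. Thus $P$, $\xi$ and $\eta$ are random variables. For $z\in D$ and $k\in\mathbb Z$, define $\gamma_k(z)\in\Gamma$ by $a_kz\in\gamma_k(z)D$. Each $\gamma_k$ takes finitely many values. The map $\mathsf Tz=\gamma_1(z)^{-1}a_1z$ preserves $\mu$, and
$$\gamma_{k+l}=\gamma_k\cdot(\gamma_l\circ \mathsf T^k),\qquad P\circ \mathsf T^k=\gamma_k^{-1}P .$$
Let $H$ denote Shannon entropy. For $k\ge1$ put
$$h_k=H(\gamma_{-k}\mid P),\qquad\bar J=\int J(z,1)\,d\mu .$$
The two identities above show that $h_{k+l}\le h_k+h_l$ and $H(\gamma_k)=H(\gamma_{-k})$.

\medskip
\emph{Step 1: conditioning on the hyperplane costs little.} The process $g_i=\gamma_1\circ \mathsf T^i$ is stationary and takes finitely many values. So the mutual information between $(g_{-k},\dots,g_{-1})$ and $(g_i)_{i\ge0}$ is $o(k)$. The first block determines $\gamma_{-k}$, and the second determines $\eta=\lim_{l\to+\infty}\gamma_lo$. Hence $H(\gamma_{-k})\le H(\gamma_{-k}\mid\eta)+o(k)$. By Proposition \ref{finitely}, $H(\gamma_{-k}\mid\eta)\le h_k+\log N_0$. Therefore
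\begin{equation}\label{step1}
H(\gamma_k)\le h_k+o(k).
\end{equation}

\medskip
\emph{Step 2: a lower bound from the future.} For $z\in D$ put
$$A(z)=\{z'\in D':P(z')\text{ meets }\gamma_k(z)D_0\},\qquad F_k(z)=\wmu(A(z)).$$
If a leaf meets the set $\{\gamma_k=\gamma_k(z)\}$ at a point $w$, its intersection with this set lies in $CB_k(w)$. On the other hand $B(w)\subset A(z)$, and $J(w,k)=J(z,k)+O(1)$ by Lemma \ref{balls}(3). Integrating over the leaves, we get
$$\mu\{\gamma_k=\gamma_k(z)\}\le Ce^{-J(z,k)}F_k(z).$$
By Jensen's inequality,
\begin{equation}\label{step2}
H(\gamma_k)\ge k\bar J-C-\log\int F_k\,d\mu .
\end{equation}
The functions $F_k$ are uniformly bounded, so \eqref{step1} and \eqref{step2} give $\lim h_k/k\ge\bar J$. By subadditivity, this limit is an infimum. Thus
\begin{equation}\label{hk}
h_k\ge k\bar J\quad\text{for every }k.
\end{equation}

\medskip
\emph{Step 3: an upper bound from the past.} Put
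$$p_k(P,\gamma)=\mu(\gamma_{-k}=\gamma\mid P),\qquad\ell_k(P,\gamma)=\lambda_P(D'\cap a_k\gamma D').$$
By Lemma \ref{liou}(2), $\sum_\gamma\ell_k(P,\gamma)\le C$. We claim that for $z\in D\cap\wZ_P$ and $q=a_{-k}z$,
\begin{equation}\label{shadow}
\ell_k(P,\gamma_{-k}(z))\ge ce^{-J(q,k)}.
\end{equation}
Let $O$ be the set of $q'\in\wZ_P$ with $\eta(q')=\eta(q)$ and $d(q,q')<1$. Its points lie on distinct leaves. By Lemma \ref{balls}, each $B_k(q')$ lies in $a_{-k}D'\cap\gamma_{-k}(z)D'$, and $J(q',k)=J(q,k)+O(1)$. Since $\lambda_P$ is flow invariant and Lebesgue on leaves,
$$\ell_k(P,\gamma_{-k}(z))\ge ce^{-J(q,k)}\,\lambda_P\Big(\bigcup_{q'\in O}B(q')\Big).$$
The union contains a ball of fixed radius about $q$ in $\wZ_P$, so \eqref{shadow} follows from Lemma \ref{liou}(2).

Consider the relative entropy
$$I_k(P)=\sum_\gamma p_k(P,\gamma)\log\frac{p_k(P,\gamma)}{\ell_k(P,\gamma)}\ \ge\ -C .$$
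By \eqref{shadow}, $\int I_k\,d\mu\le k\bar J-h_k+C$. With \eqref{step1} and \eqref{hk}, this gives two conclusions:
\begin{equation}\label{step3}
H(\gamma_k)\le k\bar J+o(k),\qquad\sup_k\int I_k\,d\mu<\infty .
\end{equation}

\medskip
\emph{Step 4: absolute continuity.} Disintegrate $\wmu=\int\wmu_P\,dm_0(P)$ over $\HH$. Since $\mu$ is horospherical, $\wmu_P=\int\Leb_\xi\otimes dt\,d\tau_P(\xi)$ for a finite measure $\tau_P$ on $\partial\Omega_P$. We claim that $\tau_P\ll\sigma_P$ for almost every $P$.

Otherwise, the part of $\wmu$ which is fibrewise singular to $\lambda_P$ is non-zero. It is $\Gamma$-invariant, so it charges $D$. Hence, with positive probability, there is a compact set $Y\subset\partial\Omega_P$ with $\sigma_P(Y)=0$ and $\mu(\xi\in Y\mid P)=\alpha>0$. For such a $P$ let
$$\Gamma_k=\{\gamma_{-k}(z):\ z\in D\cap\wZ_P,\ \xi(z)\in Y\}.$$
Then $p_k(P,\Gamma_k)\ge\alpha$. If $\gamma\in\Gamma_k$ and $z'\in D'\cap a_k\gamma D'$, then $\xi(z')$ is within $Ce^{-ck}$ of $Y$, by \eqref{angle}. Hence $\ell_k(P,\Gamma_k)\to0$. The log-sum inequality gives $I_k(P)\to\infty$. This contradicts \eqref{step3} and Fatou's lemma.

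\medskip
\emph{Step 5: the density is constant.} Let $\Delta_P=d\tau_P/d\sigma_P$. Partition $\wZ$ according to $P(z)$, $\eta(z)$ and the translate of $D$ containing $a_{-k}z$. For $z\in\wZ_P$, let $\lambda_z^k$ be the conditional probability of $\lambda_P$ on the atom of $z$. Put
$$\Psi_k(z)=\int\min\Big(1,\Big|\frac{\Delta_P(\xi(z'))}{\Delta_P(\xi(z))}-1\Big|\Big)\,d\lambda^k_z(z').$$
This function is defined $\wmu$-almost everywhere. It is $\Gamma$-invariant because $\gamma_*\wmu_P$ is proportional to $\wmu_{\gamma P}$. Moreover $\Psi_k=\Psi_0\circ a_{-k}$. For fixed $P$,
$$\int_D\Psi_k\,d\wmu_P\le\int_D\int\big|\Delta_P(\xi(z'))-\Delta_P(\xi(z))\big|\,d\lambda_z^k(z')\,d\lambda_P(z).$$

In this integral $z'\in D'$, by Lemma \ref{balls}(4). So the distributions of both $z$ and $z'$ are dominated by $\lambda_P|_{D'}$. Also $\xi(z')$ is within $Ce^{-ck}$ of $\xi(z)$. Approximating $\Delta_P$ in $L^1(\sigma_P)$ by continuous functions, we see that the right side tends to zero. By dominated convergence, $\int\Psi_0\,d\mu=\int\Psi_k\,d\mu\to0$. So $\Psi_0=0$ almost everywhere.

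The conditional measure of $\lambda_P$ given $\eta$ is equivalent to $\sigma_P\otimes dt$. So the following holds for almost every $z$ and all $k\ge0$. We have $\Delta_P(\xi')=\Delta_P(\xi(z))$ for $\sigma_P$-almost every $\xi'$ such that the geodesic $(\xi',\eta(z))$ meets the interior of the translate of $D_0$ containing $x(a_kz)$. By recurrence, $x(a_kz)$ is at a definite distance from the boundary of that translate for infinitely many $k$. Geodesics ending at $\eta(z)$ are asymptotic, so every $\xi'\ne\eta(z)$ satisfies the condition for some $k$. Thus $\Delta_P$ is constant.

\medskip
\emph{Step 6: conclusion.} We have shown that $\wmu=\int\lambda_P\,dm(P)$ for a measure $m$ on $\HH$. By Lemma \ref{liou}, $m$ is $\Gamma$-invariant and Radon. If $m$ has an atom $P$, then $\Gamma P$ is locally finite. So $P$ is periodic, and $\mu=\mu_P$ by ergodicity.

Suppose that $m$ has no atom. Let $\mathcal K=P(D')$, a compact subset of $\HH$. By Lemma \ref{liou}(2) and \eqref{angle}, for $z\in D$,
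$$F_k(z)\le C\,m\{Q\in\mathcal K:\ b(z,Q)\le Ce^{-ck}\}.$$
Put $\rho=e^{-ck/2}$. Separating the cases $\delta<\rho$ and $\delta\ge\rho$, we get
$$F_k(z)\le C\,\Phi_\rho(z)+C\,m\{Q\in\mathcal K\setminus\{\pm P(z)\}:\ b(z,Q)\le C\rho\,\delta(z,Q)\}.$$
The integral of the first term is $O(\rho^\kappa)$ by Proposition \ref{avoid}. So is that of the second, by Lemma \ref{good} and Fubini's theorem. Now \eqref{step2} gives $H(\gamma_k)\ge k\bar J+ck-C$, which contradicts \eqref{step3}. This proves Theorem \ref{class}. \qed

\section{Equidistribution of hypersurfaces and applications}
Let $Q$ be periodic, and let $m$ be the counting measure on $\Gamma Q$. The set
$$U_\rho=\{z\in Z:\ \delta(z,Q')<\rho\text{ for some }Q'\in\Gamma Q\}$$
is an open neighborhood of $Z_Q$, and $\Phi_\rho\ge1$ on $U_\rho\setminus(Z_Q\cup Z_{-Q})$.

\begin{proof}[Proof of Theorem \ref{dense}]
Let $P$ be non-periodic and fix a leaf in $\wZ_P$. For almost every $w$ on it, every limit $\mu$ of the measures \eqref{emp} is horospherical. By Proposition \ref{avoid}, we may also assume that $\mu(U_\rho)\le C_Q\rho^\kappa$ for all periodic $Q$ and all small rational $\rho$. So $\mu(Z_Q)=0$ for each of the countably many periodic $Q$. By Theorem \ref{class}, almost every ergodic component of $\mu$ is full.

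If $\psi\in C(HM)$ has mean zero for $\mu_{SRB}$, it follows that $\int r\cdot(\psi\circ\pi)\,d\mu=0$ for every such limit $\mu$. Hence
$$\frac1T\int_0^Tr(a_tw)\,\psi(\pi(a_tw))\,dt\longrightarrow0.$$
Passing to Hilbert length, we see that the ray of $\pi(w)$ equidistributes to $\mu_{SRB}$. This property depends only on the endpoint $\eta(w)$, and the leaf is $\partial\Omega_P$ minus a point. The density follows because $\mu_{SRB}$ has full support.
\end{proof}

For an invariant probability measure $\mu$ on $Z$, define its \emph{normal exponent} by
$$\chi(\mu)=\int\log\frac{|f|_{x(a_1z)}}{|f|_{x(z)}}\,d\mu(z),\qquad\text{where }P(z)=\ker f .$$
The integrand is a continuous function on $Z$.

\begin{proposition}\label{normal}
If $P$ is periodic, then $\chi(\mu_P)=0$. If $\Omega$ is not an ellipsoid and $\mu$ is ergodic and full, then $\chi(\mu)>0$.
\end{proposition}
\begin{proof}
The group $\Gamma_P$ multiplies $f$ by scalars. So the differential of $x\mapsto\log|f|_x$ is a $\Gamma_P$-invariant $1$-form on $\Omega_P$. The first assertion is then Lemma \ref{liou}(3).

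For $\zeta\in\partial\Omega$, let $(x_t)$ be any ray ending at $\zeta$, and put
$$\Sigma(\zeta)=\Big\{g\in V^*:\ \limsup_{t\to\infty}\tfrac1t\log|g|_{x_t}\le0\Big\}.$$
This is an equivariant Borel family of subspaces. By Lemma \ref{chi2} and Oseledets' theorem, $\Sigma(\zeta)$ has codimension at least $2$ for Lebesgue almost every $\zeta$. Consider the set of elements of $\Lambda^2V^*$ whose image in $\Lambda^2(V^*/\Sigma(\zeta))$ vanishes for almost every $\zeta$. It is a proper $\Gamma$-invariant subspace. By Zariski density, it is zero.

Suppose that $\chi(\mu)\le0$. By Birkhoff's theorem, $f\in\Sigma(\eta)$ for $\wmu$-almost every $(\xi,f/\theta_\xi,\eta)$. Since $\mu$ is full, this holds Lebesgue almost everywhere on some $\UU(z)$. So for one pair $(\theta_\xi,f)$ and almost every $\zeta$,
$$f-\frac{f(\zeta)}{\theta_\xi(\zeta)}\,\theta_\xi\in\Sigma(\zeta).$$
Then $f\wedge\theta_\xi$ is a non-zero element of the subspace above, a contradiction.
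\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
Let $P_j$ be periodic hyperplanes in distinct $\Gamma$-orbits, and let $\mu$ be a weak limit of the measures $\mu_{P_j}$. It is horospherical. For a fixed periodic $Q$, Proposition \ref{avoid} gives $\mu_{P_j}(U_\rho)\le C_Q\rho^\kappa$ for all large $j$. Hence $\mu(Z_Q)=0$. By Theorem \ref{class}, almost every ergodic component of $\mu$ is full.

If $\Omega$ were not an ellipsoid, Proposition \ref{normal} would give both $\chi(\mu)>0$ and $\chi(\mu)=\lim\chi(\mu_{P_j})=0$. So the structure is hyperbolic. A hyperbolic manifold of finite volume and dimension at least three with infinitely many closed totally geodesic hypersurfaces is arithmetic, by \cite[Theorem 1.1]{BFMS}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{orbits}]
Points outside $\overline\Omega$ are hyperplanes meeting $\Omega^*$, and the hypothesis is self-dual. So it suffices to prove the statement for hyperplanes meeting $\Omega$, without co-orientation. Periodic hyperplanes have closed orbits, and Theorem \ref{finite} gives the finiteness.

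Let $P$ be non-periodic, and let $X$ be the closure of its orbit. By the proof of Theorem \ref{dense}, the closed set $\{z:P(z)\in X\}$ carries a full measure. So it contains some $\UU(z)$. This means that $X$ contains all hyperplanes through the codimension two subspace $\ker f\cap\ker\theta_\xi$, apart from $\ker\theta_\xi$. The tangent flags whose codimension two subspace has this property form a non-empty closed invariant set. By minimality, all tangent flags have it. Every hyperplane meeting $\Omega$ contains the codimension two subspace of a tangent flag, and therefore lies in $X$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{shape}]
Let $\zeta$ be as in Theorem \ref{dense}. The limit does not depend on the chart, so we use \eqref{graph} with $\eta=\zeta$. Let $x_t=\zeta+e^{-2t}\xi$. By cocompactness, the section of $\Omega$ by $x_t+E$ is comparable to the ellipsoid $\{|e|_{x_t}<|\zeta|_{x_t}\}$. By \eqref{vol} and convexity, the cap of height $\eps=e^{-2t}$ has volume $\asymp\eps\,S(x_0,x_t)$.

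Up to a bounded error, $\log S(x_0,x_t)$ is the integral along the ray of $\frac d{dt}\log(|\zeta|^n_{x_t}|\xi|_{x_t})$. This is a continuous function on $HM$, and its mean for $\mu_{SRB}$ is $-h_{SRB}$ by Lemma \ref{chi2}. So $S(x_0,x_t)=\eps^{h_{SRB}/2+o(1)}$.
\end{proof}

\end{document}
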